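\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kb}{\bar k}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Nearly maximal regulators]{Nearly Maximal Regulators of Real Quadratic Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

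\begin{abstract}
Gauss's conjecture on single-class genera of indefinite binary lattices asks for real quadratic fields whose regulator is as large as the class number formula allows. Over $\F_q[t]$, this means a regulator exponential in the genus $g$ of the field. For every fixed $q=p^f$ we construct real quadratic extensions of $\F_q(t)$ with regulator at least $\exp(cg^{\theta})$, where $\theta=\max\{1/2,\,f/(f+2)\}$ if $p=2$ and $\theta=f/(f+7)$ otherwise. In every characteristic, the exponent thus comes arbitrarily close to its largest possible value $1$. The conjecture itself remains open.
\end{abstract}

\maketitle

\section{Introduction}

For most kinds of integral lattices it is known which genera consist of a single class. In the definite case of rank at least $3$, \textsc{Lorch} and \textsc{Kirschmer} \cite{LK} completed the list begun by \textsc{Watson}. In the definite binary case the obstacle was a possible Landau--Siegel zero, which is excluded by the zero-free half-plane announced in \cite{QRH}. For indefinite lattices of rank at least $3$, \textsc{Eichler}'s theorem on spinor genera reduces the question to local data.

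This leaves the indefinite binary lattices. \textsc{Gauss} \cite[Art.~304]{Gauss} expected single-class genera to be abundant among them. The modern form of his conjecture is that infinitely many real quadratic fields have class number one. By the class number formula, a field of discriminant $D$ would then need a regulator of size $D^{1/2+o(1)}$. The classical construction of \textsc{Yamamoto} \cite{Yamamoto} gives regulators $\gg(\log D)^3$; see \cite{Reiter,Bernardini} for refinements of his method.

The same problem arises over $\F_q[t]$, where the theory goes back to \textsc{Artin} \cite{Artin}, and it is open for every fixed $q$. \textsc{Schmidt} \cite{Schmidt} and \textsc{Friesen} \cite{Friesen} study class number one when the genus is bounded and $q$ varies. \textsc{Lachaud} and \textsc{Vl\u{a}du\c{t}} \cite{LV} keep $q$ fixed, but let the degree over $\F_q(t)$ grow. For quadratic extensions with fixed $q$, the genus $g$ plays the role of $\log D$. We know of no published lower bound for their regulators that grows faster than a fixed power of $g$.

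\subsection{Statement of results}

A separable quadratic extension $K$ of $\F_q(t)$ is \emph{real} if the place $t=\infty$ splits in it. We write $h_K$ for the class number of the integral closure of $\F_q[t]$ in $K$, and $R_K$ for the regulator, that is, the degree of a fundamental unit. From here on, ``genus'' means the genus $g$ of the field. One always has $h_KR_K=q^{g+o(g)}$.

\begin{theorem}\label{thm:main}
Let $q=p^f$ be a prime power, and put
\[
\theta(q)=\begin{cases}\max\left\{\frac12,\ \frac{f}{f+2}\right\}, & p=2,\\[1mm] \frac{f}{f+7}, & p\text{ odd}.\end{cases}
\]
There are a constant $c=c(q)>0$ and real quadratic extensions $K$ of $\F_q(t)$ of arbitrarily large genus $g$ with
\[
R_K\geq\exp\bigl(cg^{\theta(q)}\bigr)\qquad\text{and}\qquad h_K\leq q^g\exp\bigl(-cg^{\theta(q)}\bigr).
\]
\end{theorem}

No exponent larger than $1$ is possible for any $q$, so the following consequence is optimal up to $\varepsilon$.

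\begin{corollary}\label{cor:main}
Let $\varepsilon>0$, let $p$ be any prime, and fix $q=p^f$ with $f\geq 7/\varepsilon$. Then infinitely many real quadratic extensions of $\F_q(t)$ satisfy $R_K\geq\exp(g^{1-\varepsilon})$.
\end{corollary}

Over $\F_2$ the fields are explicit and satisfy $R_K\geq 2^{\sqrt g/4}$; see Remark~\ref{rem:explicit}. The analogue of Corollary~\ref{cor:main} over $\Z$ would be a regulator of size $\exp((\log D)^{1-\varepsilon})$. We do not reach the exponent $1$, and we do not prove Gauss's conjecture for any $q$.

\section{Preliminaries}

Throughout, $k=\F_q$ with $q=p^f$, and $\kb$ is an algebraic closure of $k$. We put $\wp(z)=z^p-z$. The letter $Y$ denotes a power $q^d$ of $q$. Implied constants depend at most on $q$.

\subsection*{Regulators and class numbers}

Let $K$ be a real quadratic extension of $k(t)$, let $C$ be its smooth projective curve, and let $P_+,P_-\in C(k)$ be the points above $t=\infty$. Then $R_K$ is the order of $P_+-P_-$ in $\Pic^0(C)$, and $h_KR_K=\#\Pic^0(C)$; cf.~\cite[Chapter~14]{Rosen}.

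Put $s_n=q^n+1-\#C(\F_{q^n})$. Then
\[
\log\#\Pic^0(C)=g\log q-\sum_{n\geq1}\frac{s_n}{nq^n}.
\]
Since $C$ is a double cover of $\PP^1$, and by \textsc{Weil}'s theorem, $|s_n|\leq\min\{q^n+1,\,2gq^{n/2}\}$. Splitting the sum at $n=2\log_q g$ gives, for $g\geq2$,
\begin{equation}\label{eq:hR}
q^g/\log g\ll h_KR_K\ll q^g\log g .
\end{equation}

\begin{lemma}\label{lem:push}
Let $\varphi\colon C_{\kb}\to X$ be a non-constant morphism of smooth projective curves over $\kb$. Then the order of $\varphi(P_+)-\varphi(P_-)$ in $\Pic^0(X)$ divides $R_K$.
\end{lemma}

\begin{proof}
The push-forward of a principal divisor is principal.
\end{proof}

\subsection*{Additive polynomials}

A \emph{stable subspace} is a finite $\F_p$-subspace $W\subset\kb$ that is preserved by the Frobenius map $w\mapsto w^q$. If $\#W=p^m$, then
\[
T_W(y):=\prod_{w\in W}(y-w)=\sum_{i=0}^m a_iy^{p^i}
\]
with $a_i\in k$, $a_0\neq0$ and $a_m=1$. We use \textsc{Ore}'s adjoint \cite{Ore} in the form
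\[
A_W(z):=\sum_{i=0}^m a_i^{p^{-i}}z^{p^{m-i}}\in k[z].
\]
This is a separable additive polynomial of degree $\#W$.

\begin{lemma}\label{lem:adjoint}
Let $W$ be a stable subspace of order $p^m$.
\begin{enumerate}
\item For every $w\in\kb$ there is an additive polynomial $S_w\in k(w)[z]$ with
\[
wA_W(z)=T_W(w)z^{p^m}+\wp(S_w(z)).
\]
In particular, $wA_W=\wp(S_w)$ for $w\in W$. The map $w\mapsto S_w$ commutes with the Galois action over $k$.
\item If $U\subseteq W$ is stable, then $A_W=A_U\circ B$ for an additive $B\in k[z]$.
\item If $W\cap\F_Y=0$, then $A_W$ permutes $\F_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $c_i=wa_i^{p^{-i}}z^{p^{m-i}}$. Then $c_i^{p^i}=a_iw^{p^i}z^{p^m}$ and $c_i^{p^i}-c_i=\wp\bigl(\sum_{j<i}c_i^{p^j}\bigr)$. Take $S_w=-\sum_i\sum_{j<i}c_i^{p^j}$.

(2) Identify additive polynomials with elements of $k[\tau]\subset k[\tau,\tau^{-1}]$, where $\tau a=a^p\tau$. The rule $(a\tau^i)^*=\tau^{-i}a$ defines an anti-automorphism, and $A_W=T_W^*\tau^m$. Let $\#U=p^n$ and $W'=T_U(W)$. Then $T_W=T_{W'}T_U$. Hence $A_W=A_UB$ with $B=\tau^{-n}T_{W'}^*\tau^m\in k[\tau]$.

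(3) Otherwise some $w\in\F_Y^*$ satisfies $\Tr_{\F_Y/\F_p}(wA_W(b))=0$ for all $b\in\F_Y$. By (1), the trace of $T_W(w)b^{p^m}$ vanishes for all $b$. So $T_W(w)=0$, that is, $w\in W$.
\end{proof}

\subsection*{Counting points}

Let $X/\F_Y$ be a smooth projective geometrically connected curve of genus $r$, with a rational point $\infty$. For every non-trivial character $\chi$ of $\Pic^0(X)$, Weil's theorem \cite[Chapter~9]{Rosen} gives
\begin{equation}\label{eq:weil}
\Bigl|\sum_{Q\in X(\F_Y)}\chi(Q-\infty)\Bigr|\leq(2r-2)\sqrt Y .
\end{equation}
We also need the following standard estimate.

\begin{lemma}\label{lem:count}
Let $Z$ be a finite \'etale cover of degree $m$ of the complement of two or three rational points in $\PP^1_{\F_Y}$. Suppose that at these points all ramification groups of upper index greater than $b\geq0$ act trivially on the fibre. Let $\nu$ be the number of geometric components of $Z$ that are defined over $\F_Y$. Then
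\[
|\#Z(\F_Y)-\nu Y|\leq(3b+2)m\sqrt Y .
\]
\end{lemma}

\begin{proof}
In the trace formula for $Z$, the group $H^0_c$ vanishes, and $H^2_c$ has dimension at most $m$ and contributes $\nu Y$. Each Swan conductor of the permutation sheaf is at most $bm$. So the Euler--Poincar\'e formula \cite[2.3]{Katz} gives $\dim H^1_c\leq 2m+3bm$. The eigenvalues on $H^1_c$ have absolute value at most $\sqrt Y$.
\end{proof}

\section{The fields attached to a stable subspace}

\begin{definition}
For a stable subspace $W$, let $C_W$ be the smooth projective curve given by
\begin{align*}
y^2+y&=A_W(z)^3 &&\text{if $p=2$},\\
x-x^{-1}&=A_W(z) &&\text{if $p$ is odd}.
\end{align*}
Let $K_W$ be its function field, viewed as an extension of $k(t)$ with $t=1/z$. We write $R_W$ for the regulator of $K_W$.
\end{definition}

The points $P_\pm$ above $z=0$ are $(z,y)=(0,0),(0,1)$ if $p=2$, and $(z,x)=(0,\pm1)$ if $p$ is odd. So $K_W$ is real.

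\begin{lemma}\label{lem:genus}
The genus of $C_W$ is $\#W$ if $p=2$, and $\#W-1$ if $p$ is odd. If $p=2$, there is a single point $\infty$ above $z=\infty$, and it is the only fixed point of the involution $\iota\colon y\mapsto y+1$.
\end{lemma}

\begin{proof}
For odd $p$ we have $K_W=k\bigl(z,\sqrt{A_W(z)^2+4}\bigr)$, and $A_W^2+4$ is square-free of degree $2\#W$.

Let $p=2$ and $\#W=2^m$. The polynomial $A_W\cdot A_W^2$ is a combination of monomials $z^{2^i+2^j}$ with $0\leq i\leq m$ and $1\leq j\leq m+1$. Modulo $\wp(k[z])$, such a term can be replaced by a multiple of $z^{1+2^{|i-j|}}$, or of $z$ if $i=j$. The value $|i-j|=m+1$ occurs exactly once, with non-zero coefficient. So $A_W^3$ is equivalent to a polynomial of odd degree $2^{m+1}+1$, and both claims follow.
\end{proof}

\section{Strategy}

By Lemma~\ref{lem:push}, it suffices to map $C_W$ to auxiliary curves so that $P_+-P_-$ goes to divisors of large order. These divisors need not be defined over $k$. We let them depend on a parameter in $\F_Y$, where $Y=q^d$. Once $Y$ exceeds a fixed power of the size we aim for, Weil's bounds show that a good parameter exists.

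To realize this parameter on a curve over $k$, we add its $d$ conjugates to $W$. This multiplies the genus by at most $p^d=Y^{1/f}$. Thus $Y$ choices cost a factor of only $Y^{1/f}$, which is why $\theta(q)$ tends to $1$. In Section~\ref{sec:even} the parameter moves a point on one fixed curve of large genus. In Section~\ref{sec:odd} it moves a large set of curves of genus $p-1$ inside one family.

Several ingredients come from earlier work. Descending to a hyperelliptic curve through a compositum of Artin--Schreier extensions is the idea of \textsc{Gaudry}, \textsc{Hess} and \textsc{Smart} \cite{GHS}. The curves $C_W$ for $p=2$ belong to the family studied by \textsc{van der Geer} and \textsc{van der Vlugt} \cite{GV}. Character sums are used to find elements of large order in \cite{Shoup,SV}, and counting distinct products is used for the same purpose in \cite{GS}. The Kummer theory in Section~\ref{sec:odd} follows \cite{Ribet}; for elliptic curves over function fields, compare \cite{HV}.

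\section{Even characteristic}\label{sec:even}

Let $p=2$. Fix $h\geq2$ and put $r=2^h$.

\subsection{A curve with a nearly cyclic class group}

Choose a primitive polynomial $\mu$ of degree $h$ over $\F_2$, and let $\phi$ be the map $w\mapsto w^q$. The additive polynomial $\mu(\phi)$ is separable, so it has a root $w_0\neq0$. The space $U=\F_2[\phi]w_0$ is a one-dimensional vector space over the field $\F_2[\phi]/(\mu)\cong\F_r$, and $\phi$ acts on it as a generator of $\F_r^*$. Thus $U$ is a stable subspace of order $r$, and $\phi$ permutes $U\setminus\{0\}$ in a single cycle.

Let $X=C_U$, a curve of genus $r$, and let $J$ be its Jacobian. The double cover $X\to\PP^1$ has only one branch point. By the Deuring--Shafarevich formula, $J(\kb)$ therefore has no $2$-torsion.

In the rest of this section, $d$ is a power of $2$ and $Y=q^d$. Since $r-1$ is odd, $\phi^d$ is also transitive on $U\setminus\{0\}$. In particular $U\cap\F_Y=0$.

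\begin{lemma}\label{lem:rank}
Every subgroup $G$ of $J(\F_Y)$ is generated by four elements. Hence its exponent is at least $(\#G)^{1/4}$.
\end{lemma}

\begin{proof}
Put $u=A_U(z)$. The extension $\kb(X)/\kb(u)$ has degree $2r$. For $w\in U$ it contains a root $S_w(z)$ of $\wp(\xi)=wu$ and a root $y+S_w(z)$ of $\wp(\xi)=u^3+wu$. These $2r$ right-hand sides form an $\F_2$-space whose non-zero elements have odd degree in $u$. By Artin--Schreier theory, the extension is Galois with elementary abelian group $\Gamma$ of order $2r$. Its quadratic subextensions are rational, except for those of the elliptic curves
\[
E_w\colon\ \xi^2+\xi=u^3+wu\qquad(w\in U).
\]
Let $\pi_w\colon X\to E_w$ be the map $(z,y)\mapsto(u,\,y+S_w(z))$.

Suppose that $D\in J(\kb)$ satisfies $\pi_{w*}D=0$ for all $w\in U$. Then $\sum_{\gamma\in H}\gamma D=0$ for every subgroup $H$ of index $2$ in $\Gamma$. It follows that $\sum_{\gamma\in\Gamma}\chi(\gamma)\gamma D=0$ for every character $\chi$ of $\Gamma$. Summing over $\chi$ gives $2rD=0$, so $D=0$.

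Now let $D\in J(\F_Y)$. The conjugates of $\pi_{w_0*}D$ over $\F_Y$ are the points $\pi_{w*}D$ with $w\in U\setminus\{0\}$. Hence $D\mapsto(\pi_{0*}D,\pi_{w_0*}D)$ embeds $J(\F_Y)$ in $E_0(\kb)\times E_{w_0}(\kb)$. Every finite subgroup of this product is generated by four elements.
\end{proof}

\subsection{Moving the point}

The next lemma is the central step. It brings an arbitrary point of $X$ under the rational point $P_+$ by adding one element to $W$.

\begin{lemma}\label{lem:move}
Let $Q=(b,c)$ be an affine point of $X(\kb)$. Put $\beta=A_U(b)$ and $w(Q)=\beta^2+\sqrt\beta$. If $W$ is a stable subspace containing $U$ and $w(Q)$, then the order of $Q-\infty$ in $J(\kb)$ divides $R_W$.
\end{lemma}

\begin{proof}
Write $w=w(Q)$ and $A_W=A_U\circ B$. On $C_W$ put $u=A_W(z)$, so that $u^3=\wp(y)$. By Lemma~\ref{lem:adjoint} for $W$, we have $wu=\wp(S_w(z))$. Also $\beta^3=\wp(c)$ and $\beta u^2=\wp(\sqrt\beta\,u)+\sqrt\beta\,u$. Therefore
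\begin{align*}
A_U(B(z)+b)^3=(u+\beta)^3&=u^3+\beta u^2+\beta^2u+\beta^3\\
&=\wp\bigl(y+\sqrt\beta\,u+S_w(z)+c\bigr).
\end{align*}
So $(z,y)\mapsto\bigl(B(z)+b,\ y+\sqrt\beta\,u+S_w(z)+c\bigr)$ is a non-constant morphism $C_W\to X$ over $\kb$. It sends $P_+$ to $Q$ and $P_-$ to $\iota Q$. We have $Q-\iota Q\sim2(Q-\infty)$, and $J(\kb)$ has no $2$-torsion. Now apply Lemma~\ref{lem:push}.
\end{proof}

\subsection{Lower bounds}

\begin{proposition}\label{prop:sqrt}
Let $h\geq 2$ be a power of $2$, and let $W=U+\F_{r}$. Then $C_W$ has genus $g$ with $r\leq g\leq r^2$, and $R_W\geq2^{r/4}\geq2^{\sqrt g/4}$.
\end{proposition}

\begin{proof}
The bounds on $g$ follow from Lemma~\ref{lem:genus}. Take $d=2h$. For each $\beta\in\F_r$, Lemma~\ref{lem:adjoint}(3) provides $b\in\F_Y$ with $A_U(b)=\beta$. The equation $\wp(c)=\beta^3$ has a solution in $\F_{r^2}\subseteq\F_Y$. This gives $r$ points $Q_\beta=(b,c)\in X(\F_Y)$ with distinct $z$-coordinates, and $w(Q_\beta)\in\F_r$. By Lemma~\ref{lem:move}, $R_W$ annihilates the group $G$ generated by the classes $Q_\beta-\infty$.

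We claim that the $2^r$ subset sums of these classes are distinct. If two different subsets $I,I'\subseteq\F_r$ had the same sum, then
\[
E=\sum_{\beta\in I\setminus I'}Q_\beta+\sum_{\beta\in I'\setminus I}\iota Q_\beta
\]
would be linearly equivalent to $n\infty$ with $0<n\leq r$. A function on $X$ whose only pole is at $\infty$, of order at most $2r$, is a polynomial in $z$. So $E$ would be invariant under $\iota$. This is impossible, because the points of $E$ have distinct $z$-coordinates and none is fixed by $\iota$.

Thus $\#G\geq2^r$, and Lemma~\ref{lem:rank} gives $R_W\geq2^{r/4}$.
\end{proof}

\begin{remark}\label{rem:explicit}
Let $q=2$, and let $\sum_j\mu_jT^j$ be any primitive polynomial over $\F_2$ whose degree $h\geq2$ is a power of $2$. Applying Proposition~\ref{prop:sqrt} with the reciprocal polynomial as $\mu$ shows that the field defined by
\[
y^2+y=\Bigl(\sum_{j=0}^h\mu_j\bigl(t^{-2^{h+j}}+t^{-2^j}\bigr)\Bigr)^3
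\]
has genus $g=4^h$ and regulator at least $2^{\sqrt g/4}$.
\end{remark}

\begin{proposition}\label{prop:even}
There are stable subspaces $W$ for which the genus $g$ of $C_W$ is arbitrarily large and
\[
\log R_W\gg g^{f/(f+2)}\log g .
\]
\end{proposition}

\begin{proof}
Let $d\geq16$ be a power of $2$, and put $h=fd/2-4$. Then $\sqrt Y=16r$. The number $N=\#X(\F_Y)$ is at least $Y-2r\sqrt Y=7Y/8$, so $2r\sqrt Y\leq N/7$.

Let $G$ be a proper subgroup of $J(\F_Y)$. Choose a character $\chi$ of prime order $\ell$ that is trivial on $G$. Applying \eqref{eq:weil} to the powers of $\chi$, we get
\[
\#\{Q\in X(\F_Y):\ Q-\infty\in G\}\leq\frac N\ell+2r\sqrt Y\leq\frac{3N}4 .
\]

Let $e$ be the exponent of $J(\F_Y)$, and let $\ell^a>1$ be a prime power exactly dividing $e$. The elements whose order is not divisible by $\ell^a$ form a proper subgroup. Hence $\ell^a$ divides the order of $Q-\infty$ for at least a quarter of all $Q\in X(\F_Y)$. Summing over $\ell$ and averaging over $Q$, we find a point $Q$ with
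\[
\log\ord(Q-\infty)\geq\tfrac14\log e\geq\tfrac1{16}\log\#J(\F_Y)\geq\tfrac r8\log(16r-1).
\]
Here we used Lemma~\ref{lem:rank} and the bound $\#J(\F_Y)\geq(\sqrt Y-1)^{2r}$. This point $Q$ is affine, since $Q-\infty\neq0$.

Let $W$ be spanned by $U$ and the conjugates of $w(Q)\in\F_Y$ over $k$. There are at most $d$ conjugates, so
\[
r\leq g=\#W\leq2^dr=(16r)^{2/f}r\leq256\,r^{(f+2)/f}.
\]
Lemma~\ref{lem:move} gives $\log R_W\gg r\log r$, and the claim follows.
\end{proof}

\section{Odd characteristic}\label{sec:odd}

Let $p$ be odd.

\subsection{A family of curves}

For $w\neq0$, let $X_w$ be the curve $z^p-z=w(x-x^{-1})$. Its closure in $\PP^1\times\PP^1$ is
\begin{equation}\label{eq:pencil}
x_0x_1\,(z_1^p-z_1z_0^{p-1})=w\,(x_1^2-x_0^2)\,z_0^p .
\end{equation}
For $w\neq0$ this is a smooth curve of bidegree $(2,p)$, hence geometrically irreducible of genus $p-1$. Let $\Delta_w$ be the class of $(0,1)-(0,-1)$, in the coordinates $(z,x)$. For $w\in\kb^*$ let $n(w)$ be its order.

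\begin{lemma}\label{lem:divides}
If $W$ is a stable subspace and $0\neq w\in W$, then $n(w)$ divides $R_W$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:adjoint}(1), $(z,x)\mapsto(S_w(z),x)$ maps $C_W$ to $X_w$. It sends $P_\pm$ to $(0,\pm1)$, so Lemma~\ref{lem:push} applies.
\end{proof}

The Jacobians of the $X_w$ form an abelian scheme $\cA$ of dimension $p-1$ over $\operatorname{Spec}k[w,w^{-1}]$, with a section $\Delta$. Put $F=\kb(w)$. The automorphism $z\mapsto z+1$ has a rational quotient, so it induces an action of $\cO=\Z[\zeta_p]$ on $\cA$, defined over $k$.

At $w=0$, the curve \eqref{eq:pencil} is a union of $p+2$ lines with only nodes as singularities. Hence $\cA$ has purely toric semistable reduction there \cite[9.7]{BLR}. In particular, $\cA$ has no non-zero constant isogeny factor over any finite extension $F'$ of $F$. By the Lang--N\'eron theorem \cite{Conrad}, each group $\cA(F')$ is then finitely generated.

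\begin{lemma}\label{lem:nontorsion}
The point $\Delta\in\cA(F)$ has infinite order.
\end{lemma}

\begin{proof}
The function field of the generic fibre is $\kb(z,x)$. Suppose that $\varphi\in\kb(z,x)$ has divisor $n\bigl((0,1)-(0,-1)\bigr)$ on the generic fibre.

An irreducible curve in $\PP^1\times\PP^1$ on which $w$ is not constant defines a closed point of the generic fibre. This point is not $(0,\pm1)$, because $z$ and $x\mp1$ cannot both vanish along a curve. So the divisor of $\varphi$ on $\PP^1\times\PP^1$ is supported on members of the pencil \eqref{eq:pencil}. The members with $w\neq0,\infty$ are reduced and irreducible, and we remove them by multiplying $\varphi$ by an element of $F^*$. The two remaining members consist of lines $x=\text{const}$ and $z=\text{const}$. Hence we may assume that $\varphi=\varphi_1(x)\varphi_2(z)$.

For $j\in\F_p$, both $z-j$ and $x\mp1$ are uniformizers at the point $(j,\pm1)$ of the generic fibre. So
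\[
\ord_{(j,1)}\varphi-\ord_{(j,-1)}\varphi=\ord_1\varphi_1-\ord_{-1}\varphi_1
\]
does not depend on $j$. It equals $2n$ for $j=0$ and $0$ for $j=1$. Thus $n=0$.
\end{proof}

\subsection{Monodromy}

Let $\ell\equiv1\pmod p$ be a prime. It splits completely in $\cO$, and $\cA[\ell]$ is the direct sum of the $p-1$ subgroups $\cA[\lambda]$ with $\lambda\mid\ell$. Each of them has dimension $2$ over $\F_\ell$. Choose one $\lambda$, let $V'$ be the sum of the other subgroups, and put
\[
V=\cA[\lambda],\qquad T=[\ell]^{-1}(\Delta)/V' .
\]
Both are finite \'etale of degree $\ell^2$ over $k[w,w^{-1}]$, and $T$ is a torsor under $V$. The absolute Galois group of $F$ acts on a geometric fibre of $T$ by affine maps. Let $G$ be its image, and let $\bar G\subseteq\GL(V)$ be the group of linear parts.

\begin{lemma}\label{lem:monodromy}
There are constants $\ell_0\geq5$ and $b\geq0$ such that the following hold for all $\ell\geq\ell_0$.
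\begin{enumerate}
\item Ramification groups of upper index greater than $b$ act trivially on $V$ and $T$.
\item The inertia group at $w=0$ has an element that acts on $V$ as a transvection.
\item $\bar G$ contains $\SL(V)$.
\item $G$ contains all translations.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a finite Galois extension $F_1/F$, of degree $n$, over which $\cA$ is everywhere semistable. The inertia groups of $F_1$ act unipotently on $V$ \cite[Exp.~IX]{SGA7}, so they act on $T$ through $\ell$-groups.

(1) Let $b\geq0$ bound the upper ramification breaks of $F_1/F$. A ramification group of index greater than $b$ is a pro-$p$ group contained in an inertia group of $F_1$. It therefore acts trivially.

(2) The inertia invariants of $\cA[\ell]$ at $w=0$ are the $\ell$-torsion points of the special fibre of the N\'eron model \cite[Lemma~2]{ST}. The identity component of this fibre is a torus of dimension $p-1$. If $\ell$ does not divide the number of components, the invariants thus have dimension $p-1$. Inertia acts unipotently on each of the $p-1$ planes $\cA[\lambda]$, so it fixes exactly one line in each.

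(3) Suppose that $\bar G$ stabilizes a line of $V$, acting on it by a character $\chi$. Then $\chi$ is everywhere unramified over $F_1$. So $\chi^n$ is everywhere unramified over $F$, and hence trivial. Consequently $\chi$ is trivial over the maximal unramified abelian extension $F_2$ of $F_1$ of exponent dividing $n$. This extension is finite and does not depend on $\ell$. Now $\cA(F_2)$ has a point of order $\ell$, which is possible for only finitely many $\ell$. For all other $\ell$, the group $\bar G$ is irreducible. If it also has an element of order $\ell$, it contains $\SL(V)$ by \cite[Proposition~15]{Serre}. So (3) follows from (2).

(4) By (3), the group of translations in $G$ is $0$ or $V$. Suppose it is $0$, so that $G\cong\bar G$. The element of $G$ with linear part $-1$ is central and has a unique fixed point. This point is then fixed by all of $G$. So there is a point $\delta$ with $\ell\delta=\Delta$ whose conjugates over $F$ all lie in $\delta+V'$.

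Choose $\alpha\in\cO$ congruent to $1$ modulo $\lambda$ and to $0$ modulo the other primes above $\ell$. Then $\alpha\delta\in\cA(F)$, and
\[
\Delta=\ell\cdot\alpha\delta+(1-\alpha)\Delta\in\lambda\cA(F).
\]
The $\cO$-module $\cA(F)$ is finitely generated. By Lemma~\ref{lem:nontorsion} there is an $\cO$-linear map $\psi\colon\cA(F)\to\cO$ with $\psi(\Delta)\neq0$. We get $\lambda\mid\psi(\Delta)$, which holds for only finitely many $\lambda$.
\end{proof}

\subsection{Correlations}

For $\ell\geq\ell_0$ with $\ell\equiv1\pmod p$, define a function on $\F_Y$ by $\Phi_\ell(0)=0$ and
\[
\Phi_\ell(w)=\#V_w(\F_Y)-\#T_w(\F_Y)\qquad(w\neq0).
\]
Since $T_w$ is a torsor under $V_w$, the value $\Phi_\ell(w)$ is $0$ if $T_w$ has a rational point, and $\#V_w(\F_Y)$ otherwise. If $\ell\nmid n(w)$, then $\Delta_w$ is $\ell$ times a multiple of itself, so $T_w$ has a rational point. Hence $\Phi_\ell\geq0$, and
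\begin{equation}\label{eq:detect}
\Phi_\ell(w)>0\quad\Longrightarrow\quad w\neq0\ \text{ and }\ \ell\mid n(w).
\end{equation}

\begin{lemma}\label{lem:moments}
Uniformly in $\ell$, $Y$ and $a\in\F_Y^*$, with sums over $w\in\F_Y$,
\begin{align*}
\sum\Phi_\ell(w)&=Y+O(\ell^2\sqrt Y),\\
\sum\Phi_\ell(w)^2&\leq(2\ell+1)Y+O(\ell^4\sqrt Y),\\
\sum\Phi_\ell(w)\Phi_\ell(w+a)&=Y+O(\ell^4\sqrt Y).
\end{align*}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:count} with the constant $b$ of Lemma~\ref{lem:monodromy}. This bound on the breaks is preserved by fibre products and by translations of $w$.

The geometric components of $V$ are $0$ and $V\setminus0$, and $T$ is geometrically connected. This gives the first estimate. For the second, $\Phi_\ell(w)^2\leq\#(V\times V)_w(\F_Y)$. The group $\SL(V)$ has $2\ell+1$ orbits on $V\times V$: one for the zero pair, $\ell+1$ on pairs spanning a line, and $\ell-1$ on bases.

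For the third, let $V^a$ and $T^a$ be the pull-backs under $w\mapsto w+a$. Let $N\subseteq G$ be the image of the subgroup of the absolute Galois group of $F$ that acts trivially on $T^a$, and hence on $V^a$. Then $N$ is normal in $G$. It contains the image of inertia at $w=0$, since $T^a$ is unramified there.

So the linear parts of $N$ include a transvection and all its conjugates under $\SL(V)$. These generate $\SL(V)$. Taking commutators with the translations in $G$, we see that $N$ contains the translations by $(\gamma-1)V$ for all $\gamma\in\SL(V)$, hence all translations. Thus $N$ is transitive on $V\setminus0$ and on $T$.

It follows that the geometric components of $V\times V^a$, $V\times T^a$, $T\times V^a$ and $T\times T^a$ are the products of components of the factors. Their numbers are $4$, $2$, $2$ and $1$, and all are defined over $\F_Y$. The terms $w=0$ and $w=-a$ of the sum vanish. So the sum equals $(4-2-2+1)Y+O(\ell^4\sqrt Y)$.
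\end{proof}

\subsection{Choice of the subspace}

\begin{proposition}\label{prop:odd}
There are stable subspaces $W$ for which the genus $g$ of $C_W$ is arbitrarily large and
\[
\log R_W\gg g^{f/(f+7)} .
\]
\end{proposition}

\begin{proof}
Let $e$ be large. Put $M=q^e$ and $Y=M^8$. Choose $0<c_0\leq\frac12$, depending only on $q$, so that all error terms in Lemma~\ref{lem:moments} are at most $Y/2$ in absolute value for $\ell\leq c_0M$. Let $\mathcal L$ be the set of primes $\ell\equiv1\pmod p$ with $\ell_0\leq\ell\leq c_0M$. For $\ell\in\mathcal L$ and $\beta\in\F_Y$ put
\[
\Sigma_\ell(\beta)=\sum_{a\in\F_M}\Phi_\ell(\beta+a).
\]
By Lemma~\ref{lem:moments},
\[
\frac1Y\sum_\beta\Sigma_\ell(\beta)\geq\frac M2,\qquad
\frac1Y\sum_\beta\Sigma_\ell(\beta)^2\leq M\Bigl(2\ell+\frac32\Bigr)+\frac32M^2\leq4M^2 .
\]
By the Cauchy--Schwarz inequality, $\Sigma_\ell(\beta)>0$ for at least $Y/16$ values of $\beta$. Averaging over $\beta$, we find a single $\beta\in\F_Y$ with
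\[
\sum_{\ell\in\mathcal L,\ \Sigma_\ell(\beta)>0}\log\ell\ \geq\ \frac1{16}\sum_{\ell\in\mathcal L}\log\ell\ \gg\ M .
\]
The last step is the prime number theorem in arithmetic progressions.

Now put
\[
W=\F_M+\sum_{i=0}^{7e-1}\F_p\,\beta^{q^i}.
\]
The trace $\sum_{j=0}^7\beta^{q^{je}}$ lies in $\F_M$, so $\beta^{q^{7e}}\in W$. Hence $W$ is stable, and
\[
M\leq g+1=\#W\leq p^{7e}M=M^{(f+7)/f}.
\]
The space $W$ contains $\beta+\F_M$. By \eqref{eq:detect} and Lemma~\ref{lem:divides}, every $\ell\in\mathcal L$ with $\Sigma_\ell(\beta)>0$ divides $R_W$. Therefore $\log R_W\gg M\geq g^{f/(f+7)}$.
\end{proof}

\section{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
The lower bound for $R_K$ follows from Propositions~\ref{prop:sqrt} and~\ref{prop:even} if $p=2$, and from Proposition~\ref{prop:odd} if $p$ is odd. By \eqref{eq:hR} we have $h_K\ll q^g(\log g)/R_K$. This gives the bound for $h_K$ when $g$ is large, after halving $c$. Finally, $\theta(q)\geq f/(f+7)>1-7/f$ for every $p$, which proves the corollary.
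\end{proof}

\begin{table}[h]
\caption{The exponent $\theta(q)$ for $q=p^f$}
\begin{tabular}{llllllll}
\toprule
$f$ & $1$ & $2$ & $4$ & $8$ & $16$ & $32$ & $64$\\
\midrule
$p=2$ & $1/2$ & $1/2$ & $2/3$ & $4/5$ & $8/9$ & $16/17$ & $32/33$\\
$p$ odd & $1/8$ & $2/9$ & $4/11$ & $8/15$ & $16/23$ & $32/39$ & $64/71$\\
\bottomrule
\end{tabular}
\end{table}

\begin{remark}
In Propositions~\ref{prop:even} and~\ref{prop:odd}, the loss in the exponent comes entirely from the $\F_p$-linear combinations of the conjugates of the parameter. They increase the genus, but the proofs draw no new primes from them. In the setting of Section~\ref{sec:odd}, reaching $\theta=1$ would require showing that the different cosets of $\F_M$ in $W$ contribute mostly different primes to $R_W$. We have not been able to prove this.
\end{remark}

\end{document}
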